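\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\eps{\varepsilon}
\def\d{{\rm d}}
\def\1{{\mathbf 1}}
\def\ls{\lesssim}
\def\lp{\preccurlyeq}

\begin{document}

\title{On the mean-field limit to the Vlasov--Poisson equation for arbitrary times with a cutoff below $N^{-1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The three-dimensional Vlasov--Poisson equation, attractive or repulsive, is derived on every bounded time interval from the deterministic motion of $N$ particles whose interaction is softened at distance $N^{-\beta}$, with $\beta$ arbitrarily close to $6/11$. Earlier results for arbitrary times required $\beta<5/12$. When $\beta>1/2$, only a vanishing fraction of the particles ever comes within the softening distance of another one.
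\end{abstract}

\section{Introduction}

Let $N$ particles with phases $z_i=(x_i,v_i)\in\R^3\times\R^3$ move according to
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=F_i:=\frac1N\sum_{j\ne i}K_N(x_i-x_j).
\end{equation}
The force $K_N=-\nabla V_N$ is a softened version of $K=-\nabla V$, where $V(x)=\pm|x|^{-1}$. The initial phases are independent with common density $f_0$, and there is no other randomness. The expected limit as $N\to\infty$ is the Vlasov--Poisson equation
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\rho,\qquad \rho_t=\int f_t\,\d v .
\end{equation}
For $f_0\in C_c^\infty(\R^6)$ and either sign, \eqref{VP} has a global smooth solution, compactly supported on bounded time intervals \cite{Pf,Sch}.

The limit was justified for smooth forces in \cite{BH,Do}, for singularities weaker than $|x|^{-1}$ in \cite{HJ}, for locally square integrable forces in \cite{BDJ}, and for the planar Coulomb force in \cite{DJ}. The repulsive Coulomb force in $\R^3$ is treated for monokinetic data in \cite{Se} and with velocity noise in \cite{FW}. Very recently He and Lin \cite{HL1,HL2} proved the limit for $K_N=K$, with both signs, on a short interval $[0,T_0(f_0)]$. For large data and arbitrary times, the results known to us need a cutoff at distance $N^{-\beta}$. Lazarovici and Pickl \cite{LP} allow $\beta<1/3$, Gra{\ss} \cite{Gr} allows $\beta<7/18$, and Feistl-Held and Pickl \cite{FP} allow $\beta<5/12$.

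The last three papers compare each particle with a characteristic of \eqref{VP}, and need most deviations to stay below the cutoff. Since deviations of size $N^{-1/2}$ are expected, $\beta=1/2$ is a natural limit for this comparison. It is also a physical threshold: in unit time a typical particle passes within distance $R$ of about $NR^2$ others, so it avoids the softened region only if $\beta>1/2$. In this paper we cross that threshold. Fix $T>0$.

\begin{hypothesis}\label{hyp}
\begin{itemize}
\item[\rm(i)] $f_0\in C_c^\infty(\R^6)$ is a probability density with $|\nabla^kf_0|\le C_{k,\eta}f_0^{1-\eta}$ for all $k\ge1$ and $\eta\in(0,1)$.
\item[\rm(ii)] $V_N$ is smooth and even, and for some $\beta\in(0,6/11)$,
$$|\nabla^kV_N(x)|\le C_k(|x|+N^{-\beta})^{-1-k},\qquad k\ge0.$$
\item[\rm(iii)] $\|(K_N-K)*\rho_t\|_\infty\le CN^{-3/4}$ for $t\le T+1$.
\end{itemize}
\end{hypothesis}

Condition (i) holds for the standard bump function and hence, by Jensen's inequality, for its convolution with any compactly supported probability measure. For $3/8<\beta<6/11$, conditions (ii) and (iii) hold for the Plummer potential $\pm(|x|^2+N^{-2\beta})^{-1/2}$. They also hold for the convolution of $V$ with a radial mollifier of radius $N^{-\beta}$, in which case $K_N=K$ outside that radius. In both examples the error in (iii) is $O(N^{-2\beta}\log N)$.

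Let $f_{N,k}(t)$ be the joint density of $k$ of the particles at time $t$. Our result is the following.

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp} and let $\eps>0$. For all large $N$:
\begin{itemize}
\item[\rm(a)] $\sup_{t\le T}\|f_{N,k}(t)-f_t^{\otimes k}\|_{L^1}\le\sqrt k\,N^{-5/11+\eps}$ for $1\le k\le N$.
\item[\rm(b)] If $|\phi|\le1$ and $|\nabla\phi|\le1$, then with probability at least $1-\exp(-N^{1/11})$,
$$\sup_{t\le T}\Big|\frac1N\sum_i\phi(z_i(t))-\int\phi f_t\Big|\le N^{-5/11+\eps}.$$
\item[\rm(c)] If $\beta>1/2$, then with probability at least $1-\exp(-N^{1/11})$ at most $N^{2-2\beta+\eps}$ particles come within distance $N^{-\beta}$ of another particle during $[0,T]$.
\end{itemize}
\end{theorem}

The theorem does not remove the cutoff: the case $K_N=K$ for arbitrary times remains open. Also, (i) asks for more regularity than the trajectory methods do, and we approximate laws and empirical measures, not individual paths.

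We bound the logarithmic density of the $N$-particle law with respect to a product law, in the spirit of the relative entropy method of Jabin and Wang \cite{JW}. While it stays below $N^{1/11+\eps}$, large deviation bounds for independent particles apply to the true system. Particles then need to be compared with characteristics only over very short steps. Section \ref{sec2} reduces the theorem to an estimate on the short range force, which is proved in Section \ref{sec3}. There we use correctors obtained by integrating along characteristics; for other uses of transport to gain on the singularity see \cite{DJ,ALF}. We also use the deletion method of Janson and Ruci\'nski \cite{JR}, the inequality of Gin\'e, Lata{\l}a and Zinn \cite{GLZ}, and the formula for the density under the flow of a vector field, as in Cruzeiro \cite{Cr}. The appendix contains the required facts on independent characteristics.

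\section{Change of measure and proof of Theorem \ref{main}}\label{sec2}

Section \ref{sec21} introduces the reference law and splits the derivative of the logarithmic density into scales. Section \ref{sec22} deduces the theorem from Proposition \ref{key}.

\subsection{The reference law and the decomposition of the force}\label{sec21}

Condition (ii) persists when $\beta$ increases, so we assume $\beta\ge1/2$. We take $\eps$ small in terms of $6/11-\beta$ and set
\begin{equation}\label{par}
\tau=N^{-1/11},\quad s=\tau^3,\quad b=N^{-\beta}=\gamma\tau^6,\quad H=N^\eps/\tau,\quad H_1=\sqrt{H/\tau}.
\end{equation}
Thus $\gamma$ is a positive power of $N$ and $\gamma\le\tau^{-1/2}$. We write $X\ls X'$ if $X\le N^{o(1)}X'$, and $X\lp X'$ if $X\le N^{C\eps}X'$ with an absolute constant $C$. These factors are deterministic and uniform in times, scales and labels. In particular $X\lp\tau^{-1}\gamma^{-1/2}$ implies $X\le H_1$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $e^{-cH}$ for a fixed $c>0$.

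Let $\chi_{t,t'}$ be the characteristic flow of \eqref{VP} from time $t$ to time $t'$. On $[0,T+1]$ it preserves volume, has bounded derivatives of all orders, and changes velocities by at most a constant. Let $\vartheta$ be the probability density proportional to $\exp(-\sqrt{1+|z|^2})$, and put
$$g_0=\frac{Nf_0+\vartheta}{N+1},\quad g_t=g_0\circ\chi_{t,0},\quad G_t=g_t^{\otimes N},\quad q_t=\nabla_v\log g_t,\quad \varrho_t=\int g_t\,\d v .$$
Since $g_0\ge c/N$ on the support of $f_0$, condition (i) gives, for each $k\ge1$,
\begin{equation}\label{g}
|\nabla^k\log g_t|\ls1,\qquad g_t+|\nabla g_t|^2/g_t\le C\vartheta\circ\chi_{t,0}\le Ce^{-|v|}.
\end{equation}
Condition (iii) gives $K_N*\varrho_t-E=O(N^{-3/4})$. We will often use $\int q_tg_t\,\d v=0$.

For the solution $Z(t)=(z_i(t))_i$ of \eqref{newton} define
$$Y(t)=\log\frac{G_0(Z(0))}{G_t(Z(t))},\qquad\text{so that}\qquad \dot Y=-\sum_iq_t(z_i)\cdot\big(F_i-E(t,x_i)\big).$$
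Note that $|\dot Y|\le N^3$. The flow of \eqref{newton} preserves volume and $f_0^{\otimes N}\le eG_0$. Therefore, for every Borel set $\Omega$ and every $y$,
\begin{equation}\label{transfer}
\P\big(Y(t)\le y,\ Z(t)\in\Omega\big)\le e^{1+y}G_t(\Omega).
\end{equation}
With a constant $\Lambda$ chosen below, let
$$h(t)=\frac{He^{\Lambda t}}{\log N},\qquad T_*=T\wedge\inf\{t:Y(t)=h(t)\}.$$
Two principles will be used repeatedly.

\emph{Transfer.} If a property holds w.o.p.\ under $G_t$, then by \eqref{transfer}, w.o.p.\ either $t>T_*$ or $Z(t)$ has the property.

\emph{Averaging.} Suppose $|X_a|\le N^C$, where $a$ ranges over a set of bounded measure, and each bound $|X_a|\le M_a$ fails with probability at most $e^{-\lambda}$. By Markov's inequality, $\int(|X_a|-M_a)_+\,\d a\le N^{C+1}e^{-\lambda/2}$ except with probability $e^{-\lambda/2}$.

Use a smooth radial partition of unity to write $V_N=V_\infty+\sum_rV_r$, where $r=2^jb\le\tau$, $j\ge0$. Here $V_\infty$ vanishes for $|x|\le\tau/2$, and
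$$|\nabla^kV_r|\le Cr^{-1-k}\1_{|x|\le2r}.$$
Let $K_r=-\nabla V_r$. As $\nabla\varrho_t$ is bounded, $|K_r*\varrho_t|\le Cr^2$ and $|\nabla K_r*\varrho_t|\le Cr$. For all $r$, including $r=\infty$, define $U_r(t,Z)=\sum_{i\ne j}\varphi_r(t,z_i,z_j)$ with
$$\aligned
\varphi_r(t,z,z')=\frac1{2N}\Big[&K_r(x-x')\cdot\big(q_t(z)-q_t(z')\big)\\
&-\1_{r>\tau^4}\big(q_t(z)\cdot K_r*\varrho_t(x)+q_t(z')\cdot K_r*\varrho_t(x')\big)\Big].
\endaligned$$
Each $\varphi_r$ has mean zero under $g_t\otimes g_t$. For $r>\tau^4$ it is \emph{canonical}, that is, it has mean zero in each variable separately. We have
\begin{equation}\label{split}
-\dot Y=U_\infty+\sum_{r\le\tau}U_r+\sum_iq_t(z_i)\cdot E'(t,x_i),
\end{equation}
where $E'$ is a deterministic field with $|E'|\le C\tau^8$.

\begin{proposition}\label{key}
With overwhelming probability,
$$\sup_{t\le T_*}\Big|\int_0^tU_r(u,Z(u))\,\d u\Big|\ls H_1\qquad\text{for all }r\le\tau,$$
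and the number of particles that come within distance $b$ of another during $[0,T_*]$ is $\ls N^2b^2$.
\end{proposition}

\subsection{Proof of Theorem \ref{main}}\label{sec22}

We apply Lemma \ref{pairs}, whose notation we use from now on, to $\varphi_\infty$. We have
$$\|\varphi_\infty\|_\infty\ls(N\tau^2)^{-1},\qquad \mu(\varphi_\infty)\ls N^{-1},\qquad \E\varphi_\infty^2\ls(N^2\tau)^{-1}.$$
Moreover $\|\varphi_\infty\|_{\rm op}\le C/N$ with a true constant. Indeed, if $\|\phi\|_{L^2(g_t)}=1$, then by \eqref{g} the function $\int|\phi|(1+|q_t|)g_t\,\d v$ is bounded in $L^1\cap L^2(\R^3)$, while $|x|^{-2}\in L^1+L^\infty$. Taking $\lambda=2h(t)$, we obtain a constant $C_0$, independent of $\Lambda$, such that for large $N$
$$G_t\big(|U_\infty|>C_0h(t)\big)\le Ce^{-2h(t)}.$$
By \eqref{transfer}, $\P(t\le T_*,\ |U_\infty(t,Z(t))|>C_0h(t))\le Ce^{-h(0)}$.

The last term in \eqref{split} is a centered independent sum under $G_t$, so it is $\ls\sqrt{NH}\,\tau^8\le1$ w.o.p. Choose $\Lambda=2C_0$. Averaging in time and Proposition \ref{key} give, except with probability $e^{-ch(0)}$,
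$$Y(t)\le\tfrac12h(t)+N^{o(1)}H_1<h(t)\qquad\text{for all }t\le T_*.$$
On this event $T_*=T$ and $\sup_{t\le T}Y(t)\le H$. In particular (c) holds.

By Hoeffding's inequality, $|N^{-1}\sum_i\phi(z_i)-\int\phi g_t|\le2\sqrt{H/N}$ outside a set of $G_t$-measure $2e^{-2H}$. Also $\|g_t-f_t\|_{L^1}\le2/N$. Applying \eqref{transfer} on a time grid of mesh $N^{-3}$ proves (b), since speeds and accelerations are at most $N$.

Finally, the relative entropy of $f_{N,N}(t)$ with respect to $G_t$ is at most $1+\E Y(t)\le2H$. By superadditivity and symmetry, that of $f_{N,k}(t)$ with respect to $g_t^{\otimes k}$ is at most $4kH/N$. Pinsker's inequality gives (a). \qed

\section{The short range part of the force}\label{sec3}

We first explain the plan for Proposition \ref{key}. At a fixed time, the available bound on $U_r$ is about $\sqrt{H/r}$, which is too large. Its average along characteristics over a time $\tau$ has size only $H_1$. The difference is the derivative along characteristics of a corrector $\Psi$, so we must bound the change of $\Psi$ caused by the forces $F_i-E$.

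For $r>\tau^4$ this can be done at each instant. For $r\le\tau^4$ we use time steps of length $s$. In each step we set aside about $H$ particles, about which we know only a bound on their acceleration. The others stay close to characteristics. Since $\Psi$ is chosen to be a divergence and the flow preserves volume, the change of $\Psi$ is almost the divergence of a very small vector field. This gives the cancellation we need.

\subsection{The scales $\tau^4<r\le\tau$}

Fix a smooth function $\omega$ on $[0,\infty)$, supported in $[0,1]$, with $\omega(0)=1$. Let $\Psi=\sum_{i\ne j}\psi(t,z_i,z_j)$, where
$$\psi(t,z,z')=\int_0^\tau\omega(u/\tau)\,\varphi_r(t+u,\chi_{t,t+u}z,\chi_{t,t+u}z')\,\d u .$$
Define $\tilde\Psi$ in the same way with $\omega'$ in place of $\omega$. Along \eqref{newton},
\begin{equation}\label{dPsi}
\frac{\d\Psi}{\d t}=-U_r-\frac{\tilde\Psi}\tau+2X,\qquad X=\sum_i\big(F_i-E(t,x_i)\big)\cdot\sum_{j\ne i}\nabla_v\psi(t,z_i,z_j).
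\end{equation}
The kernel $\psi$ is symmetric and canonical. We have $|q_t(z)-q_t(z')|\ls1\wedge|z-z'|$, and the position at time $t+u$ has $v$-derivative $O(u)$. Hence Lemma \ref{kin}(a) gives
\begin{equation}\label{psi}
\|\psi\|_\infty\ls\frac1{Nr},\quad\mu(\psi)\ls\frac{\tau r}N,\qquad
\|\nabla_v\psi\|_\infty\ls\frac\tau{Nr^2},\quad\mu(\nabla_v\psi)\ls\frac{\tau^2}N .
\end{equation}
By Lemma \ref{pairs}, $|\Psi|+|\tilde\Psi|\ls\tau H_1$ w.o.p.\ under $G_t$. We claim that also $|X|\ls H_1$ w.o.p.\ under $G_t$. Given this, integrate \eqref{dPsi} and use transfer and averaging. This yields the bound of Proposition \ref{key} on a time grid of mesh $N^{-3}$, and hence for all $t\le T_*$.

To prove the claim, fix a set $J$ of labels and let $P(z)=\sum_{j\in J}\psi(t,z,z_j)$. For each fixed $z$, Bernstein's inequality and \eqref{psi} give, w.o.p.,
\begin{equation}\label{SP}
|P(z)|\lp\tau^{11/2},\qquad|\nabla_vP(z)|\lp\tau^{5/2}.
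\end{equation}
Put $\tilde K(x,x')=K_N(x-x')-K_N*\varrho_t(x)$, so that
$$F_i-E(t,x_i)=\frac1N\sum_{l\ne i}\tilde K(x_i,x_l)+O(N^{-3/4}).$$
The error contributes $\lp N^{1/4}\tau^{5/2}=\tau^{-1/4}$ to $X$. In either variable, with the other fixed, $\E|\tilde K|\ls1$ and $\E|\tilde K|^2\ls1/b$.

\emph{Terms with $l\ne j$.} Their sum is $8$ times the average, over all subsets $J$, of
$$\sum_{i\ne l;\ i,l\notin J}k(z_i,z_l),\qquad k(z,z')=\frac1N\tilde K(x,x')\cdot\nabla_vP(z).$$
Condition on $(z_j)_{j\in J}$. W.o.p., \eqref{SP} holds outside a set of $z$ of $g_t$-measure $e^{-cH}$. Set $k=0$ for such $z$. W.o.p.\ this does not change the sum, and it changes expectations by exponentially small amounts.

The mean of $k$ in $z'$ vanishes. After integration by parts in $v$, its mean in $z$ is $-N^{-1}\int\tilde K\cdot q_tPg_t\,\d z$, up to an exponentially small error. Thus $p(k)\lp\tau^{11/2}/N$, and Lemma \ref{pairs} bounds the sum by
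$$\lp\tau^{5/2}\Big(\sqrt{H/b}+H+\frac{H^2}{Nb^2}\Big)+\sqrt{NH}\,\tau^{11/2}\lp\tau^{-1}\gamma^{-1/2}.$$
We then average over $J$.

\emph{Terms with $l=j$.} Here the kernel is $k=N^{-1}\tilde K\cdot\nabla_v\psi$. By \eqref{psi} and the Cauchy--Schwarz inequality,
$$\|k\|_\infty\ls\tau^3,\qquad N^2\,\E k^2\ls\tau^2,\qquad p(k)\le\mu(k)\ls N^{-3/2}.$$
For the mean, integrate by parts in $v$ and split at $|x-x'|=R=(\tau r^2)^{1/3}$:
$$N^2|\E k|=N\,|\E(\tilde K\cdot q_t\,\psi)|\ls\frac Rr+\frac{\tau r}{R^2}\ls\frac1\tau .$$
Lemma \ref{pairs} bounds these terms by $\ls H_1$, and the claim follows.

\subsection{The scales $r\le\tau^4$: the corrector and regular configurations}

From now on $r\le\tau^4$. For $u\ge0$ consider the following vector field in the variable $z\in\R^6$:
$$\zeta^u_t(z,z')=-\frac{V_r(x-x')}{2N}\Big(Q,\ \frac{u}{(u+s)^2}\,Q\Big),\qquad Q=q_t(z)-q_t(z').$$
The velocity component is chosen so that, transported back over a time $u+s$, the field has almost no position component. Its weighted divergence is
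$$\varphi_t^u:=g_t^{-1}{\rm div}_z(g_t\zeta_t^u)=\varphi_r+\frac{V_r(x-x')}N\Big(c_1+\frac{u}{(u+s)^2}\,c_2\Big).$$
The functions $c_1,c_2$ do not depend on $u$ and are $\ls1$, as are their derivatives in $z,z'$. We now define
$$\psi(t,z,z')=\int_0^\tau\omega(u/\tau)\,\varphi^u_{t+u}(\chi_{t,t+u}z,\chi_{t,t+u}z')\,\d u,\qquad\Psi=\sum_{i\ne j}\psi(t,z_i,z_j).$$
Let $\Psi^I$ be the same sum restricted to $i,j\in I$. Given a time $t$ and a configuration $Z$, write $\bar z_i(u)=\chi_{t,t+u}z_i$, $\bar Z=(\bar z_i)_i$ and $\bar x_{ij}=\bar x_i-\bar x_j$.

\begin{lemma}\label{corr}
Under $G_t$, w.o.p.,
\begin{gather}
|\Psi(t,Z)|+\sup_{u'\le s}\Big|\int_0^{u'}U_r(t+u,\bar Z(u))\,\d u\Big|\lp1,\label{c1}\\
\Big|\int_0^sU_r(t+u,\bar Z(u))\,\d u+\Psi(t+s,\bar Z(s))-\Psi(t,Z)\Big|\ls sH_1,\label{c2}\\
|\Psi(t,Z)-\Psi^I(t,Z)|\lp\tau^3\quad\text{whenever }|I^c|\le H\log^4N.\label{c3}
\end{gather}
\end{lemma}

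\begin{proof}
The kernels in \eqref{c1} have mean zero. By Lemma \ref{kin}(a) they satisfy $\|k\|_\infty\ls1/(Nr)$, $\mu(k)\ls\tau r/N$ and $p(k)\ls r^2/N$. Lemma \ref{pairs}, on a grid of values of $u'$, gives \eqref{c1}. By Bernstein's inequality, every row and column sum of $\psi(t,z_i,z_j)$ is
$$\ls r^2+\sqrt{H\tau/N}+H/(Nb)\lp\tau^4.$$
Together with $\|\psi\|_\infty\ls\tau^5$, this gives \eqref{c3}.

The derivative of $\psi$ along characteristics is $-\varphi_r-k$, where
$$k=\frac{V_rc_1}N+\int_0^\tau\partial_u\big(\omega(u/\tau)\varphi^u\big)\,\d u.$$
Here $\partial_u$ acts only on $\omega$ and on the superscript, and the integrand is evaluated on the characteristics at time $t+u$. We have $\E k=0$. The part $\tau^{-1}\int\omega'\varphi_r\,\d u$ obeys the preceding bounds multiplied by $\tau^{-1}$. The rest of the integral is
$$\ls\frac1{Nr}\int_0^\tau\frac{\1_{|x(u)|\le2r}}{(u+s)^2}\,\d u,$$
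with $x(u)$ the relative position. By Lemma \ref{kin}(a),(b), its second moment is $\ls r^2/(N^2s^3)$. Altogether,
$$\|k\|_\infty\ls\tau^2,\quad\mu(k)\ls\tau^4/N,\quad p(k)\ls\tau^5/N,\quad\E k^2\ls1/(N^2\tau).$$
Lemma \ref{pairs} bounds the pair sum of $k$ by $\ls H_1$. Since the characteristics carry $G_t$ to $G_{t+u}$, averaging over $u\le s$ gives \eqref{c2}.
\end{proof}

Next we describe the configurations on which one step can be controlled. Put $\nu=\sqrt{s/N}=\tau^7$ and, for $i\ne j$,
$$\kappa_{ij}=\frac1N\int_0^s\frac{\d u}{(|\bar x_{ij}|+b)^2},\qquad a_{ij}=\frac sN\int_0^s\frac{\d u}{(|\bar x_{ij}|+b)^3},$$
$$\pi_{ij}(u)=\frac{\1_{\kappa_{ij}>\nu}}{N(|\bar x_{ij}(u)|+b)^2},\qquad
B_{ij}=\int_0^s\pi_{ij}\,\d u+\frac1N\int_0^s\frac{\1_{|\bar x_{ij}|\le2\tau^4}}{(|\bar x_{ij}|+b)^2}\,\d u .$$
Given a set $I$ of labels, all sums and $\ell^p$ norms below run over $I$, and $j,l\ne i$. Set $a_i=s^2+\sum_ja_{ij}$, $B_i=\sum_jB_{ij}$,
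$$D_i(u)=\int_0^u\Big(\frac1N\sum_jK_N(\bar x_{ij}(u'))-E(t+u',\bar x_i(u'))\Big)\d u',$$
$$\mathcal S=\frac1N\sum_{i,j,l}\int_0^s\!\!\int_0^u\frac{(u-u')\,\pi_{il}(u')}{(|\bar x_{ij}(u)|+b)^3}\,\d u'\,\d u,\qquad
n_i^\sigma(R)=\#\Big\{j:\min_{[s,s+\sigma]}|\bar x_{ij}|\le R\Big\}.$$
We call $Z_I=(z_i)_{i\in I}$ \emph{regular} if the following bounds hold, with the deterministic factors provided by the next proof:
\begin{gather}
\|a\|_1\ls\tau^{-5},\qquad\|a\|_2\ls\tau^{-3/2}/\gamma,\qquad\|a\|_4\ls\tau^{1/4},\label{r1}\\
\|B\|_2\ls\tau^{3/2},\qquad\|B\|_4\ls\tau^{13/4},\qquad\mathcal S\ls\tau^2,\label{r2}\\
n_i^\sigma(R)\lp1+NR^2\sigma,\qquad\sum_i(\nu^2+B_i^2)\,n_i^\tau(R)\ls\tau^{-7}R^2,\label{r3}\\
|D_i(u)|\ls\nu+e_i+\sum_j\int_0^u\pi_{ij}\,\d u'\quad\text{with }\|e\|_2\lp\tau^{7/2}.\label{r4}
\end{gather}
Here $b\le R\le s\le\sigma\le\tau$, $u\le s$, and $e\ge0$ does not depend on $u$. Let $R_0=N^{-\eps}\tau^4$.

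\begin{lemma}\label{reg}
Under $G_t$, w.o.p., for every label $i$, every $u\le s$ and every $R\ge b$,
\begin{equation}\label{dens}
\#\{j\le N:|\bar x_{ij}(u)|\le R\}\ls NR^3+H.
\end{equation}
Moreover, w.o.p.\ the labels split as $A\cup I$, with $|A|\le H\log^4N$, in such a way that $Z_I$ is regular, $\min_{[0,s]}|\bar x_{ij}|>R_0$ for all $i\in I$ and $j\in A$, and the number of pairs in $I$ with $\min_{[0,s]}|\bar x_{ij}|\le3b$ is $\ls N^2b^2s$.
\end{lemma}

\begin{proof}
Estimate \eqref{dens} follows from Chernoff's bound on a fine time grid, since w.o.p.\ all speeds are below $N$.

\emph{Step 1: positive sums.} Call a particle slow if $|v|\le\log^2N$. We use $(|x|+b)^{-m}\le1+C\sum_RR^{-m}\1_{|x|\le R}$, with $R$ dyadic in $[b,2]$. Conditionally on $z_i$, Lemma \ref{kin}(d) gives
$$\E\kappa_{ij}^2\ls\frac s{N^2},\qquad\E\kappa_{ij}^4\ls\frac s{N^4b^2},$$
$$\E a_{ij}\ls\frac{s^2}N,\qquad\E a_{ij}^2\ls\frac{s^3}{N^2b^2},\qquad\E a_{ij}^4\ls\frac{s^5}{N^4b^6}.$$
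Also $B_{ij}\le2\kappa_{ij}$ and $N\E B_{ij}\ls N\E\kappa_{ij}^2/\nu+s\tau^4\ls\nu$. By Rosenthal's inequality, the $p$-th powers of the norm bounds in \eqref{r1} and \eqref{r2} hold in expectation.

The terms of $\mathcal S$ with $j\ne l$ have total expectation $\ls Ns^2\nu=\tau^2$. By Lemma \ref{kin}(b), those with $j=l$ have total expectation
$$\ls s^3+\max_{R'}\frac s{R'^2}\int_0^su\,(1\wedge R'/u)^3\,\d u\ls s.$$

Among slow particles, Lemma \ref{kin}(c) shows that $j$ is counted in $n_i^\sigma(R)$ with conditional probability $\ls R^2\sigma$. Hence $\E\sum_in_i^\sigma(R)^p\ls N(1+NR^2\sigma)^p$ for $p=\lceil1/\eps\rceil$. The same lemma bounds the expected number of pairs within $3b$ by $\ls N^2b^2s$.

For the sum in \eqref{r3}, write $B_i^2\le2(B_i-B_{ij})^2+2B_{ij}^2$ for each counted label $j$. The first part, together with $\nu^2$, has total expectation $\ls N^2\nu^2R^2\tau=\tau^{-7}R^2$. For the second part, Lemma \ref{kin}(a) gives
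$$N^2\kappa_{ij}^2\ls s^2+\sum_{R'}R'^{-3}\int_0^s\1_{|\bar x_{ij}|\le R'}\,|\bar v_i-\bar v_j|^{-1}\,\d u .$$
By Lemma \ref{kin}(b),(c), its total expectation is therefore
$$\ls s^2+\int_0^s\Big[\Big(1\wedge\frac R{s-u}\Big)^2+\frac1R\int_s^{s+\tau}\Big(1\wedge\frac R{u'-u}\Big)^2\d u'\Big]\d u\ls R\le\tau^{-7}R^2.$$

Apply Lemma \ref{del} to all these sums, for dyadic $R$ and $\sigma$, and to the number of particles that are not slow. W.o.p.\ there is a set $A_0$ of $H_2=\lfloor H\log^3N\rfloor$ labels outside which all particles are slow and \eqref{r1}--\eqref{r3} and the pair count hold. These bounds survive further deletions.

\emph{Step 2: isolating the deleted labels.} Join $i$ and $j$ if $\min_{[0,s]}|\bar x_{ij}|\le R_0$, and let $A$ be the union of the components meeting $A_0$. If $|A|\ge H_2+n$, the graph contains a forest with $H_2$ roots and $n$ further vertices.

Fix a labelled forest in which vertex $i$ has $c_i$ children. Integrate from the leaves, using Lemma \ref{kin}(c) and $(1+|v|)^c\le C2^cc!\,e^{|v|/2}$. The forest is present with probability at most $C^{H_2+n}(R_0^2s)^n\prod_ic_i!$. The sum of $\prod_ic_i!$ over forests counts labelled forests with ordered children, so it is at most $(4N)^{H_2+n}$. Since $NR_0^2s=N^{-2\eps}$, the choice $n=\lceil H_2/\eps\rceil$ shows that w.o.p.\ $|A|\le H\log^4N$.

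Let $I=A^c$ and $\kappa_i^A=\sum_{j\in A}\kappa_{ij}$ for $i\in I$. From \eqref{dens} and the separation of $A$ from $I$,
\begin{equation}\label{kA}
\|\kappa^A\|_1\ls Hs\lp\tau^2,\qquad\|\kappa^A\|_\infty\ls\frac{Hs}{NR_0^2}\lp\tau^5,\qquad\|\kappa^A\|_2\lp\tau^{7/2}.
\end{equation}

\emph{Step 3: proof of \eqref{r4}.} Let $d_{ij}(u)=N^{-1}\int_0^uK_N(\bar x_{ij})\,\d u'$ if $\kappa_{ij}\le\nu$ and $j$ is slow, and $d_{ij}=0$ otherwise. Summing over all labels $j\ne i$, put
$$M_i=\sup_{u\le s}\Big|\sum_j\big(d_{ij}(u)-\E[d_{ij}(u)\,|\,z_i]\big)\Big|.$$
By Step 1 and condition (iii), the conditional means add up to $\int_0^uE(t+u',\bar x_i)\,\d u'$ with error $\ls\nu$. Thus
$$|D_i(u)|\ls\nu+M_i+\kappa_i^A+\sum_{j\in I}\int_0^u\pi_{ij}\,\d u'.$$

Let $\ell=Hs$. We claim that w.o.p.\ $\sum_{i\in S}M_i\ls H\nu$ for every set $S$ of at most $H$ slow particles whose positions are $\ell$-separated. Condition on these particles. For each $i\in S$ fix a sign, a coordinate and a time on a grid of mesh $N^{-3}$, and let $\phi(z_j)$ be the corresponding sum over $i\in S$ of components of $d_{ij}$.

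Slow particles move much less than $\ell$ during the step. Hence all terms of $\phi$ but at most one are bounded by $CsN^{-1}(|x_i-x_j|+\ell)^{-2}$, and
$$|\phi|\ls\nu+\frac{Hs}{N\ell^2}\ls\nu,\qquad N\,\E\phi^2\ls H\nu^2+\frac{H^2s^2}{N\ell}\ls H\nu^2.$$
The terms with $j\in S$ contribute $\ls H^2s/(N\ell^2)\le\nu$. Bernstein's inequality, with failure probability $e^{-H\log^2N}$, and a union bound over the $N^{CH}$ choices prove the claim.

Now pick a slow particle with the largest $M_i$, discard all particles within distance $\ell$ of it, and repeat. By the claim, the slow particles discarded at stage $l\le H$ have $M_i\ls H\nu/l$, and those left after $\lfloor H\rfloor$ stages have $M_i\ls\nu$. By \eqref{dens}, each stage discards $\lp\tau^{-5}$ particles. The discarded ones therefore satisfy $\sum M_i^2\lp\tau^{-5}H^2\nu^2\lp\tau^7$. With \eqref{kA}, this proves \eqref{r4}.
\end{proof}

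\subsection{One time step and proof of Proposition \ref{key}}

Equip $\R^6$ with the norm $|z|_s=|x|/s+|v|$. Derivatives are measured in this norm and its dual. Let $W(Z_I)$ be obtained by running \eqref{newton} from $t$ to $t+s$ with only the particles in $I$, still with coupling $1/N$, and then applying $\chi_{t+s,t}$ to each particle. This is a smooth volume preserving diffeomorphism. Let $\hat W$ be the $I$-part of the configuration obtained in the same way with all $N$ particles present.

We call a vector $m\ge0$ \emph{admissible} if $m_i\ls\nu+B_i+e_i'$ for some $e'\ge0$ with $\|e'\|_2\lp\tau^{7/2}$. For regular $Z_I$ this implies
\begin{equation}\label{adm}
\|m\|_1\lp\tau^{-4},\qquad\|m\|_2\lp\tau^{3/2},\qquad\|m\|_\infty\le\|m\|_4\lp\tau^{13/4}.
\end{equation}

\begin{lemma}\label{dyn}
\begin{itemize}
\item[\rm(a)] Let $Z_I$ be regular and $\max_i|z_i'-z_i|_s\le b/\tau$. Then $(|W_i(Z')-z_i'|_s)_i$ is admissible. If $J=DW(Z')$, the blocks of $J-{\rm Id}$ and $J^{-1}-{\rm Id}$ are bounded by the entries of a symmetric matrix $\tilde M$ such that, for $1\le p\le\infty$,
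$$\|\tilde M\|_{\ell^p\to\ell^p}\lp\tau^{1/4},\qquad\|\tilde M\|_{\ell^\infty\to\ell^p}\ls\|a\|_p.$$
\item[\rm(b)] Let $Z=Z(t)$, $A$ and $I$ be as in Lemma \ref{reg}. Then $|x_i(t+u)-\bar x_i(u)|\le b$ for $i\in I$ and $u\le s$, the vector $(|\hat W_i-z_i|_s)_i$ is admissible, and
\begin{gather}
\|\hat W-W(Z_I)\|_1\lp\tau^2,\qquad\|\hat W-W(Z_I)\|_\infty\lp\tau^5,\label{d1}\\
\int_0^s\big|U_r(t+u,Z(t+u))-U_r(t+u,\bar Z(u))\big|\,\d u\ls\tau^2.\label{d2}
\end{gather}
\end{itemize}
\end{lemma}

\begin{proof}
Let $(Mm)_i=s^2m_i+\sum_ja_{ij}(m_i+m_j)$. This matrix is symmetric with row sums at most $2a_i$. Hence its norm on each $\ell^p$ is $\ls\tau^{1/4}$, and $\|Mm\|_p\le2\|a\|_p\|m\|_\infty$. By H\"older's inequality,
$$\sum_i\Big(\sum_ja_{ij}m_j\Big)^2\le\sum_{i,j}a_{ij}a_im_j^2\le\|a\|_4^{4/3}\Big(\sum_ja_jm_j^3\Big)^{2/3}\le\|a\|_4^2\|m\|_4^2,$$
so $\|Mm\|_2\le2\|a\|_4\|m\|_4$.

\emph{Step 1: trajectories.} Put $y_i(u)=x_i(t+u)-\bar x_i(u)$. Consider the maximal subinterval $[0,u_0]$ of $[0,s]$ on which $|y_i|\le b$ for $i\in I$ and $|y_j|\le R_0/4$ for $j\in A$. On it, by \eqref{dens}, the particles in $A$ have acceleration
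\begin{equation}\label{acc}
|\dot v_j|\le\mathfrak a,\qquad\mathfrak a\ls1+\frac H{Nb^2}\lp\tau^{-2}\gamma^{-2}.
\end{equation}
Thus $|y_j|\lp\tau^4\gamma^{-2}$, which is $o(R_0)$. For $i\in I$ let $m_i=\sup_{[0,u_0]}|\dot y_i|$. Condition (ii) gives
\begin{equation}\label{dy}
|\dot y_i(u)-D_i(u)|\le C\big((Mm)_i+\kappa_i^A\big).
\end{equation}
By \eqref{r2}, \eqref{r4} and \eqref{kA}, we get $\|m\|_4\lp\tau^{13/4}$, and then $\|Mm\|_2\lp\tau^{7/2}$. So $m$ is admissible and $|y_i|\le sm_i=o(b)$. Hence $u_0=s$.

The same argument applies to the system without $A$. The difference of the two solutions is bounded by $C(1-CM)^{-1}\kappa^A$, which gives \eqref{d1}.

\emph{Step 2: proof of (a).} Take any solution of the $I$-system that stays within $2b$ of the $\bar x_i$. In the norm $|\cdot|_s$, its linearized flow differs from free transport by at most $CM(1-CM)^{-1}$. The linearization of $\chi$ over the step differs from free transport by $O(s^2)$. This gives the bounds on $J$, and by the Neumann series on $J^{-1}$, with $\tilde M=C'M(1-C'M)^{-1}$.

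By continuity along the segment from $Z$ to $Z'$, positions change by $O(sb/\tau)=o(b)$, so these bounds apply on the whole segment. Finally, $W(Z')-Z'$ differs from $W(Z)-Z$ by $\ls\|a\|_2\,b/\tau\ls\tau^{7/2}$ in $\ell^2$.

\emph{Step 3: proof of \eqref{d2}.} For pairs in $I$, the change of $K_r$ is at most $C(|y_i|+|y_j|)(|\bar x_{ij}|+b)^{-3}$, and the change of $q(z_i)-q(z_j)$ is $\ls m_i+m_j$. By \eqref{r4} and \eqref{dy},
$$|y_i(u)|\ls s(\nu+e_i')+\sum_l\int_0^u(u-u')\pi_{il}(u')\,\d u',\qquad\|e'\|_2\lp\tau^{7/2}.$$
These pairs therefore contribute
$$\ls\nu\|a\|_1+\|a\|_2\|e'\|_2+\mathcal S+\|B\|_2\|m\|_2\ls\tau^2.$$

For the other pairs we bound the two terms of \eqref{d2} separately. By \eqref{dens}, pairs in $A\times I$ contribute $\ls|A|\,sH/(NR_0^2)\lp\tau^4$.

Consider a pair in $A$, with relative position $x$ and relative velocity $w$. On an interval of length $\sqrt{r/\mathfrak a}$, the vector $w$ varies by at most $2\sqrt{r\mathfrak a}$. Either $|w|\le C\sqrt{r\mathfrak a}$ throughout the interval, or a fixed component of $w$ stays comparable to $|w|$. In both cases the integral of $\1_{|x|\le2r}|w|$ over the interval is at most $Cr$. Since $|q(z_i)-q(z_j)|\ls|w|+r$ when $|x|\le2r$, the pairs in $A$ contribute
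$$\ls\frac{|A|^2}{Nr}\Big(1+s\sqrt{\mathfrak a/r}\Big)\lp\frac{\tau^2}\gamma .$$
The same bound holds along the characteristics.
\end{proof}

It remains to estimate the change of the corrector.

\begin{lemma}\label{ibp}
Under $G_t$, w.o.p., with $I$ as in Lemma \ref{reg} and $Z(t)=Z$,
$$\big|\Psi^I(t+s,Z(t+s))-\Psi^I(t+s,\bar Z(s))\big|\le\tau^2.$$
\end{lemma}

\begin{proof}
Cut the range $[0,\tau]$ of the integral defining $\psi$ into intervals $(\sigma/2,\sigma]$, with $\sigma=2^{-j}\tau$, and a last interval $[0,\sigma]$ with $s\le\sigma<2s$. Fix one interval and let $\Theta(Z_I)=\sum_{i\ne j}\theta(z_i,z_j)$ be the corresponding part of $\Psi^I(t+s,\bar Z(s))$. It suffices to show that
$$|\Theta(\hat W)-\Theta(Z_I)|\le2\delta,\qquad\delta=\tau^2\gamma^{-1/2}.$$
Write $G=g_t^{\otimes I}$, ${\rm div}_G\,\xi=G^{-1}{\rm div}(G\xi)$ and $\bar n=1+Nr^2\tau\le2\tau^{-2}$.

\emph{Step 1: $\Theta$ is a divergence.} Pull $\zeta^u_{t+s+u}$ back by $\chi=\chi_{t,t+s+u}$ and integrate against $\omega(u/\tau)$ over the chosen interval. Call the result $\xi(z,z')$, and put $\xi_i=\sum_{j\ne i}\xi(z_i,z_j)$. Since $\chi$ preserves volume and transports $g$, we have $\Theta={\rm div}_G\,\xi$.

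As $u+s$ is comparable to $\sigma$,
$$(D\chi)^{-1}=\begin{pmatrix}1+O(\sigma^2)&-(u+s)+O(\sigma^3)\\O(\sigma)&1+O(\sigma^2)\end{pmatrix},$$
and the derivatives of the error terms obey the same bounds. Applied to $(Q,uQ/(u+s)^2)$, this matrix gives the position component $sQ/(u+s)+O(\sigma^2|Q|)$. Since $\sigma^3\le s$, the image has $|\cdot|_s$-norm $O(|Q|/\sigma)$.

A perturbation of unit $|\cdot|_s$-norm moves the later positions by $O(\sigma)$ and the velocities by $O(1)$. Lemma \ref{kin}(a) therefore gives the kernel bounds
\begin{equation}\label{kb}
|\xi|_s\ls\frac1{N\sigma},\qquad|D\xi|\ls\frac1{Nr},\qquad|D\theta|\ls\frac\sigma{Nr^2},\qquad|D^2\theta|\ls\frac{\sigma^2}{Nr^3}.
\end{equation}
Both kernels vanish unless the two characteristics come within $2r$ of each other during $[s,s+\sigma]$.

\emph{Step 2: a counting estimate.} Let $Z_I$ be regular and $m$ admissible. Put $m_{ij}=m_i+m_j$, $r_{ij}=\min_{[s,s+\tau]}|\bar x_{ij}|$ and
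$$\Delta_i=\sum_j\Big(1\wedge\frac{\tau m_{ij}}r\Big)\1_{r_{ij}\le C(r+\tau m_{ij})}.$$
We claim that
\begin{equation}\label{Delta}
\|\Delta\|_2^2\lp\tau^{-5}\bar n.
\end{equation}
For dyadic $R\ge r$ let $I_R=\{i:R\le r+\tau m_i<2R\}$. Assign each pair to its member $i$ with the larger $m_i$. If $i\in I_R$, the term of this pair is at most $C(\tau m_i/R)\1_{r_{ij}\le CR}$. By the Cauchy--Schwarz inequality and \eqref{r3}, the class $I_R$ contributes to $\|\Delta\|_2^2$ at most
$$\lp(1+NR^2\tau)\frac{\tau^2}{R^2}\sum_{i\in I_R}m_i^2\,n_i^\tau(CR).$$
The last sum is $\lp\tau^{-7}R^2+\tau^7(1+NR^2\tau)\ls\tau^{-7}R^2$. This suffices when $R\le2(r+\tau^5)$. For larger $R$ we have $\tau m_i\ge R/2$ on $I_R$, and the contribution is
$$\lp(NR^2\tau)^2|I_R|\ls N^2\tau^6\|m\|_4^4\lp\tau^{-3}.$$
This proves \eqref{Delta}.

\emph{Step 3: removing $A$.} Take an admissible $m$ that bounds the displacements of both $\hat W$ and $W(Z_I)$. Only pairs with $r_{ij}\le C(r+\tau m_{ij})$ contribute to $\Theta(\hat W)-\Theta(W(Z_I))$. Those with $m_i,m_j\le\tau^4+r/\tau$ form a graph of degree $\lp\bar n$. The number of the others is
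$$\lp\sum_{m_i\ge\tau^4}N\tau^3m_i^2\le N\tau^{-5}\|m\|_4^4\lp\tau^{-3}.$$
By \eqref{d1} and \eqref{kb},
$$|\Theta(\hat W)-\Theta(W(Z_I))|\lp\frac\tau{Nr^2}\,\bar n\,\tau^2\le\tau^2\gamma^{-2}+\tau^4,$$
so this difference is at most $\delta$.

\emph{Step 4: the vector field.} Put
$$X=\Theta\circ W-\Theta,\qquad\Xi=(DW)^{-1}(\xi\circ W)-\xi .$$
Let $Z_I$ be regular, and let $Z'$ and $J$ be as in Lemma \ref{dyn}(a). Write $W=W(Z')$ and $m_i=|W_i-z_i'|_s$. At $Z'$,
$$\aligned
\Xi&=J^{-1}\big(\xi(W)-\xi(Z')\big)+(J^{-1}-{\rm Id})\,\xi(Z'),\\
DX&=\big(D\Theta(W)-D\Theta(Z')\big)J+D\Theta(Z')(J-{\rm Id}).
\endaligned$$
The characteristics from $Z'$ stay within $Cb$ of those from $Z$ up to time $s+\tau$. Hence \eqref{kb}, \eqref{r3} and Lemma \ref{dyn}(a) give
$$N\sigma\|\Xi\|_2+\frac{Nr^2}\sigma\|DX\|_2\lp\|\Delta\|_2+\bar n\|a\|_2\lp(\tau^{-5}\bar n)^{1/2}.$$
Consequently
\begin{equation}\label{v1}
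|DX\,\Xi|\lp\frac{\tau^{-5}\bar n}{N^2r^2}\le\tau^5\gamma^{-2}+\tau^7.
\end{equation}
By \eqref{adm}, at both $Z'$ and $W$ we have $|\xi_i|_s\ls n_i^\sigma(C\tau^4)/(N\sigma)\lp\tau^8$. Therefore
\begin{equation}\label{v2}
\|\Xi\|_\infty\lp\tau^8.
\end{equation}
Since $W$ preserves volume, ${\rm div}\big((DW)^{-1}\xi\circ W\big)=({\rm div}\,\xi)\circ W$. Thus
$${\rm div}_G\,\Xi-X=D\log G(Z')\,J^{-1}\xi(W)-D\log G(W)\,\xi(W),$$
and \eqref{g}, \eqref{r1} and \eqref{adm} imply
\begin{equation}\label{v3}
|{\rm div}_G\,\Xi-X|\lp\tau^8\big(\|a\|_1+\|m\|_1\big)\lp\tau^3.
\end{equation}

\emph{Step 5: conclusion.} Fix a deterministic set $I$, and let $\Omega$ be the set of regular $Z_I$ with $X>\delta$. The field $\Xi$ is smooth and bounded, so it has a global flow $S_\lambda$. Put $\lambda_0=N^\eps H/\delta\lp\tau^{-3}\gamma^{1/2}$.

By \eqref{v2}, an orbit starting in $\Omega$ moves each particle by $\lp\tau^5\gamma^{1/2}$ up to time $\lambda_0$. This is $o(b/\tau)$, so the orbit stays where Step 4 applies. By \eqref{v1}, $X$ changes by $o(\delta)$ along it, and then \eqref{v3} gives ${\rm div}_G\,\Xi\ge\delta/2$. Liouville's formula yields
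$$1\ge G(S_{\lambda_0}\Omega)=\int_\Omega\exp\Big(\int_0^{\lambda_0}({\rm div}_G\,\Xi)\circ S_\lambda\,\d\lambda\Big)G\,\d Z_I\ge e^{N^\eps H/2}\,G(\Omega).$$
The case $X<-\delta$ is handled with $-\Xi$. There are at most $\exp(2H\log^5N)$ choices of $I$. Hence w.o.p.\ $|X|\le\delta$ for the set given by Lemma \ref{reg}. Together with Step 3 this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
The scales $r>\tau^4$ have already been treated. Let $r\le\tau^4$. By transfer, w.o.p.\ the conclusions of Lemmas \ref{corr}, \ref{reg} and \ref{ibp} hold for $Z(t)$ at all times $t\le T_*$ that are multiples of $s$. Since $\bar Z(s)$ has law $G_{t+s}$ under $G_t$, we may also assume \eqref{c3} for $\bar Z(s)$.

Suppose $t+s\le T_*$. Apply \eqref{c3} to both $Z(t+s)$ and $\bar Z(s)$, and combine with Lemma \ref{ibp}, \eqref{c2} and \eqref{d2}. As $\tau^2\le sH_1$, we obtain
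$$\Big|\int_t^{t+s}U_r(u,Z(u))\,\d u+\Psi(t+s,Z(t+s))-\Psi(t,Z(t))\Big|\ls sH_1 .$$
Sum over the at most $T/s$ steps. The boundary terms and the last, incomplete step are $\lp1$ by \eqref{c1} and \eqref{d2}. This proves the first assertion.

By Lemmas \ref{reg} and \ref{dyn}(b), the number of particles that come within $b$ of another in one step is $\ls N^2b^2s+H$. Since $H/s\le N^2b^2$, the second assertion follows.
\end{proof}

\section{Appendix: some estimates for independent particles}

Let $z_1,\dots,z_n$, with $n\le N$, be independent with common law $g$. For a bounded kernel $k$ write $\E k=\E k(z_1,z_2)$, let $\|k\|_{\rm op}$ be its operator norm on $L^2(g)$, and set
$$\mu(k)=\sup_z\E\big(|k(z,z_1)|+|k(z_1,z)|\big),\qquad p(k)=\sup_z\big(|\E k(z,z_1)|+|\E k(z_1,z)|\big).$$

\begin{lemma}\label{pairs}
For $\lambda\ge1$, with probability at least $1-Ce^{-\lambda}$,
$$\aligned
\Big|\sum_{i\ne j}k(z_i,z_j)\Big|\le C\Big(&N\sqrt{\lambda\,\E k^2}+\lambda N\|k\|_{\rm op}+\lambda^{3/2}\sqrt{N\|k\|_\infty\mu(k)}\\
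&+\lambda^2\|k\|_\infty+N^{3/2}\sqrt\lambda\,p(k)+N^2|\E k|\Big).
\endaligned$$
Moreover $\E k^2\le\|k\|_\infty\mu(k)$ and $\|k\|_{\rm op}\le\mu(k)$, and the third term is at most $\lambda N\mu(k)+\lambda^2\|k\|_\infty$.
\end{lemma}

\begin{proof}
For a symmetric canonical kernel, \cite[Theorem 3.3]{GLZ} and the decoupling inequality of \cite{DM} give the bound by the first four terms, with $\sup_z\E k(z,z_1)^2$ in place of the larger quantity $\|k\|_\infty\mu(k)$. In general, symmetrize $k$ and subtract its conditional means. This increases each norm by at most a constant factor. Hoeffding's inequality bounds the subtracted part by the last two terms. The operator bound is Schur's test.
\end{proof}

The next lemma is a form of the deletion method of \cite{JR}.

\begin{lemma}\label{del}
For sets $S$ of at most $k$ labels, let $\phi_S\ge0$ depend only on $(z_i)_{i\in S}$, and let $\sum_S\E\phi_S\le M$. With probability at least $1-e^{-l}$, there is a set $A$ with $|A|\le kl$ and $\sum_{S\cap A=\emptyset}\phi_S\le eM$.
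\end{lemma}

\begin{proof}
If there is no such set, summing successively shows that the sum of $\phi_{S_1}\cdots\phi_{S_l}$ over pairwise disjoint $S_1,\dots,S_l$ exceeds $(eM)^l$. By independence its expectation is at most $M^l$.
\end{proof}

Finally, fix $z=(x,v)$ and let $z'=(x',v')$ have law $g_t$. Let $x(u)$ and $w(u)$ be the relative position and velocity of the two characteristics at time $t+u$. All times $u$ below lie in $[0,2\tau]$, and $R,R'\in[b,4]$.

\begin{lemma}\label{kin}
\begin{itemize}
\item[\rm(a)] For all $z,z'$, $\int\1_{|x(u)|\le R}|w(u)|\,\d u\le CR$. If $|x(u)|\le R$, the total time spent in $\{|x|\le R\}$ is at most $CR/|w(u)|$.
\item[\rm(b)] For $j=0,1$,
$$\E\big[\1_{|x(u)|\le R}\,\1_{|x(u')|\le R'}\,|w(u)|^{-j}\big]\le CR^3\Big(1\wedge\frac{R'}{|u-u'|}\Big)^{3-j}.$$
\item[\rm(c)] The indicator $\iota$ of the event $\{\min_{[u_0,u_0+\sigma]}|x|\le R\}$ satisfies
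$$\iota\le\1_{|x(u_0)|\le2R}+\frac1R\int_{u_0}^{u_0+\sigma}\1_{|x|\le2R}|w|\,\d u,$$
and $\E[\iota\,e^{|v'|/2}]\le CR^2\big(R+\sigma(1+|v|)\big)$.
\item[\rm(d)] $\E\big(\int_0^s\1_{|x(u)|\le R}\,\d u\big)^p\ls sR^{p+2}$ for $p=1,2,3,4$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $|\dot w|\le C|x|$, the bound $|x(u)|\le R$ implies
$$|w(u')-w(u)|\le C\tau\big(R+\tau|w(u)|\big)\qquad\text{for all }u'.$$
If $|w(u)|\ge R$, the component of $w(u')$ along $w(u)$ is comparable to both $|w(u)|$ and $|w(u')|$. Otherwise $|w(u')|\le2R$. This proves (a).

By \eqref{g}, $(x(u),w(u))$ has a density bounded by $Ce^{-|w-w_0|}$ for some $w_0$. With $x(u)$ fixed, changing $w(u)$ by a vector of length $d$ moves $x(u')$ by at least $|u-u'|d/2$. Hence the condition $|x(u')|\le R'$ confines $w(u)$ to a ball of radius $4R'/|u-u'|$, and (b) follows.

The first inequality in (c) expresses that entering the ball of radius $R$ from outside the ball of radius $2R$ requires a path of length $R$. Taking expectations gives the second. By (a), the expectation in (d) is at most
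$$\int_0^s\E\big[\1_{|x(u)|\le R}\,(s\wedge CR/|w(u)|)^{p-1}\big]\,\d u\le CsR^{p+2}\log N.\qedhere$$
\end{proof}

\end{document}
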